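\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label=(\roman*)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\bi}{\mathbf i}
\newcommand\legendre[2]{\genfrac(){}{}{#1}{#2}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
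\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Br}{Br}

\title[Galois Realisations in every Chebotarev set]{Galois Realisations of simple groups of Lie type over $\mathbb F_{p^n}$ in every Chebotarev set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix an exponent $n$ and one of the Lie types $A_1$, $B_r$, $C_r$, $D_{2r}$, $G_2$, $E_7$. We show that every Chebotarev set of primes contains a smaller one, for all of whose members $p$ the simple group of this type over $\F_{p^n}$ is a Galois group over $\Q$. In particular, $\PSL_2(\F_{p^n})$, $G_2(p^n)$ and $E_7(p^n)$ are realised for a positive proportion of the primes in any arithmetic progression.
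\end{abstract}

\maketitle

\section{Introduction}

Write $X(q)$ for the finite simple Chevalley group of type $X$ over $\F_q$, so that $A_1(q)=\PSL_2(\F_q)$. One way to organise the Inverse Galois Problem for these groups is to fix the type and the exponent and to vary the characteristic:

\begin{question}\label{Q:all}
Given $X$ and $n\geq1$, is $X(p^n)$ a Galois group over $\Q$ for every large prime $p$?
\end{question}

The constructions available for $n\geq 2$ come with splitting conditions on $p$. By a \emph{Chebotarev set} we mean the set of primes that are unramified in a given finite Galois extension of $\Q$ and have a given Frobenius class there. Such sets have positive density and include the primes in an arithmetic progression. A weaker question is whether every splitting condition can be accommodated:

\begin{question}\label{Q:cheb}
Given $X$ and $n\geq 1$, does every Chebotarev set contain infinitely many $p$ for which $X(p^n)$ is a Galois group over $\Q$?
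\end{question}

For $n=1$, Question~\ref{Q:all} has a positive answer in several types, among them $A_1$ \cite{Zyw1}, $B_r$ and $D_{2r}$ \cite{Zyw2}, and $G_2$ (see \cite{MM}). For $n=2$, Demeio and Gvirtz-Chen \cite{DGC} realise $\PSL_2(\F_{p^2})$, even regularly, as soon as some prime $\ell\leq41$ other than $31$ is a non-residue modulo $p$. Further primes are obtained non-regularly from individual modular forms \cite{DV}. For arbitrary $n$, Dieulefait and Wiese \cite{DW} realise $\PSL_2(\F_{p^n})$ for a set of primes of positive density, and for even $n$ Maeda's conjecture would give density one \cite{Wiese}. Arias-de-Reyna, Dieulefait, Shin and Wiese \cite{ADSW} realise one of $\PSp_{2r}(\F_{p^n})$ and $\PGSp_{2r}(\F_{p^n})$ for a set of positive density. Other results let the exponent grow with $p$ fixed \cite{KLS1,KLS2}, or let the rank grow with the field \cite{DR}.

No finite supply of modular forms or of Hilbert modular surfaces can settle Question~\ref{Q:cheb} for $n\geq2$: at the primes that split completely in all their coefficient fields, the residual representations are defined over $\F_p$. For instance, \cite{DGC} does not apply when $p\equiv1$ modulo $8\cdot3\cdot5\cdots41$. We give a construction that starts from the splitting condition instead, and prove the following.

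\begin{theorem}\label{Thm:main}
Let $X$ be one of the types
\[
A_1,\quad B_r\ (r\geq3),\quad C_r\ (r\geq2),\quad D_r\ (r\geq4\text{ even}),\quad G_2,\quad E_7,
\]
and let $n\geq1$. Every Chebotarev set contains a Chebotarev set $\cP$ such that the simple group $X(p^n)$ is a Galois group over $\Q$ for all $p\in\cP$. The extensions are unramified outside $p$ and a finite set of primes independent of $p$.
\end{theorem}

The answer to Question~\ref{Q:cheb} is thus positive for these types. To our knowledge this is new already for $\PSL_2(\F_{p^2})$. In types $B_r$, $D_r$, $G_2$ and $E_7$ we know of no earlier result that gives, for every $n$, even one prime $p$. Since the conclusion has the same form as the hypothesis, the theorem can be iterated:

\begin{corollary}\label{Cor:sim}
Let $a,m,b$ be positive integers with $\gcd(a,m)=1$. For a set of primes $p\equiv a\pmod m$ of positive density, all the groups $X(p^n)$ of Theorem~\ref{Thm:main} with rank and exponent at most $b$ are Galois groups over $\Q$.
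\end{corollary}

The proof passes through a prime $p_0$ at which nothing is gained. We say that a compatible system is \emph{of type $(X,n)$} at a place above $p_0$ if, roughly, its member at that place has open image in the split group of type $X$ over the unramified extension of $\Q_{p_0}$ of degree $n$ (Definition~\ref{Def:type}). No condition is put on the residual image, and in our examples it is solvable.

\begin{theorem}\label{Thm:exist}
Let $X$ and $n$ be as in Theorem~\ref{Thm:main}. Every Chebotarev set contains a prime $p_0$ for which some compatible system is of type $(X,n)$ at a place above $p_0$.
\end{theorem}

Openness of the image leaves its mark on finitely many Frobenius polynomials. These force a large \emph{residual} image at every prime whose Frobenius is close to that of $p_0$:

\begin{theorem}\label{Thm:transfer}
Let $(\rho_\iota)$ be a compatible system of type $(X,n)$ at a place $\iota_0$, and let $\sigma_0$ be a Frobenius element at $\iota_0$. There is a finite Galois extension $L_0/\Q$ with the following property. If $p$ is unramified in $L_0$ and a Frobenius element at a place $\iota$ above $p$ agrees with $\sigma_0$ on $L_0$, then $X(p^n)$ is a quotient of the image of $\rho_\iota$.
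\end{theorem}

Theorem~\ref{Thm:exist} rests on the lifting theorem of Fakhruddin, Khare and Patrikis \cite{FKP} and on the potential automorphy theorem of Barnet-Lamb, Gee, Geraghty and Taylor \cite{BLGGT}. Lifting and potential automorphy were combined to produce exceptional monodromy in \cite{BCE}, following \cite{Pat}, and solvable representations were lifted to open image in \cite{FKP,Tang}. The scalars of order $4$ that keep us inside the simple group play the part of the quadratic nebentypus in \cite{Zyw1}. The proof of Theorem~\ref{Thm:transfer} draws on Serre's Frobenius tori and their use by Larsen and Pink \cite{LP,Lar}, and on the recognition of Weyl groups from factorisation types as in \cite{JKZ}. What we add is the use of one freely chosen prime of small residual image to prescribe the exponent, the simple group and the Frobenius class together.

We do not answer Question~\ref{Q:all}, nor do we obtain a set of primes of density one, and our realisations are not regular. See Remark~\ref{Rem:limits}.

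We fix notation in \S\ref{Sec:notation} and prove Theorem~\ref{Thm:transfer} in \S\ref{Sec:tori}. The results on lifting and automorphy that we need are recalled in \S\ref{Sec:prelim}, and Theorem~\ref{Thm:exist} is proved in \S\ref{Sec:construction}. Theorem~\ref{Thm:main} follows in \S\ref{Sec:main}.

\section{Notation and terminology}\label{Sec:notation}

We write $\Gamma_F$ for the absolute Galois group of a field $F$, put $\Gamma=\Gamma_\Q$, and fix a complex conjugation $c\in\Gamma$ and $i=\sqrt{-1}\in\ov\Q$. For $q=p^n$, the unramified extension of $\Q_p$ of degree $n$ is $\Q_q$, with ring of integers $\Z_q$. A \emph{place} above $p$ is an embedding $\iota:\ov\Q\to\ov\Q_p$. A \emph{Frobenius element} at $\iota$ is a $\sigma\in\Gamma$ with $\iota\sigma=\varphi\iota$ for some $\varphi\in\Gamma_{\Q_p}$ inducing $x\mapsto x^p$ on the residue field.

A \emph{compatible system} is a family of continuous semisimple representations $\rho_\iota:\Gamma\to\GL_N(\ov\Q_p)$, one for each place, together with a number field $M\subset\ov\Q$, a finite set of primes $S$ and polynomials $P_\ell\in M[x]$ for $\ell\notin S$. We require that $\rho_\iota$ be unramified at each $\ell\notin S\cup\{p\}$ and that $\rho_\iota(\Frob_\ell)$ have characteristic polynomial $\iota(P_\ell)$.

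To each type we attach a split group $H\subset\GL(V)=\GL_N$ over $\Z[1/2]$, treating $A_1$ as $C_1$:
\[
\begin{array}{c|cc|ccc}
 &\multicolumn{2}{c|}{\text{symplectic types}}&\multicolumn{3}{c}{\text{orthogonal types}}\\
X&C_r&E_7&B_r&D_r&G_2\\ \hline
H&\Sp_{2r}&E_7^{\mathrm{sc}}&\SO_{2r+1}&\SO_{2r}&G_2\\
N&2r&56&2r+1&2r&7
\end{array}
\]
We put $K=\Q(i)$ in the symplectic types and $K=\Q$ in the orthogonal types. In the symplectic types $H$ is simply connected, contains $-1$ and has no outer automorphisms.

All weights of $V$ have multiplicity one. We use a basis of weight vectors, so that a split maximal torus $T\subset H$ consists of diagonal matrices. Let $\Phi$ be the root system and $W$ the Weyl group, and let $\widehat W$ be the group of permutations of the $N$ diagonal entries that preserve $T$. Then $\widehat W=W$, except in type $D_r$, where $\widehat W$ is the group of all signed permutations of the standard basis $e_1,\dots,e_r$ of the character lattice.

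Let $\wt H\to H\to H^\ad$ be the simply connected cover and the adjoint quotient, and let $\wt T$ be the preimage of $T$. The group $\widehat W$ normalises $W$, preserves $\Phi$ and acts on $\wt T$. The centre of $\wt H$ is a power of $\mu_2$, and $X(q)$ is the image of $\wt H(\F_q)$ in $H^\ad(\F_q)$.

\begin{definition}\label{Def:type}
Let $\iota_0$ be a place above an odd prime $p_0$ and put $E=\Q_{p_0^n}$. A compatible system is \emph{of type $(X,n)$ at $\iota_0$} if:
\begin{enumerate}
\item $\rho_{\iota_0}(\gamma)$ lies in the image of $\wt H(E)\to H(E)$ for $\gamma\in\Gamma_K$, and in $\iota_0(i)$ times this image for $\gamma\notin\Gamma_K$;
\item $\rho_{\iota_0}(\Gamma_K)$ is open in $H(E)$;
\item in the orthogonal types, each $\rho_\iota$ preserves a non-degenerate symmetric bilinear form on some open subgroup of $\Gamma$;
\item inertia at $p_0$ acts unipotently in $\rho_\iota$ for all $\iota$ not above $p_0$.
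\end{enumerate}
\end{definition}

\section{Frobenius tori and residual images}\label{Sec:tori}

In this section we prove Theorem~\ref{Thm:transfer}.

\subsection{A criterion for the full Weyl group}

Over an algebraically closed field of characteristic $\neq2$, call $t\in T$ \emph{generic} if its $N$ entries are distinct, no permutation of the entries outside $\widehat W$ takes $t$ into $T$, and $w(t)\notin Z(H)t$ for all $w\in W\setminus\{1\}$. These conditions define a dense open $\widehat W$-stable subset of $T$. Conjugates in $H$ of such elements are also called generic. By definition:
\begin{equation}\label{Eq:generic}
\begin{gathered}
\text{if $t\in T$ is generic and $t'\in T$ has the same characteristic polynomial,}\\
\text{then $t'=a(t)$ for a unique $a\in\widehat W$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{Lem:weyl}
Let $\kappa$ be a perfect field of characteristic $\neq 2$ and $\psi\in\Gamma_\kappa$. For each $w\in W$ let $t_w\in T(\ov\kappa)$ be generic with $\psi(t_w)=w(t_w)$. Let $\mathbf Y$ be a smooth connected affine $\kappa$-group with an $N$-dimensional representation. Assume that $\mathbf Y$ has $T$ or $\wt T$ as a maximal torus, acting as on $V$, and that its Weyl group $W'$ is contained in $W$. If for each $w$ some element of $\mathbf Y(\kappa)$ has the same characteristic polynomial as $t_w$, then $W'=W$.
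\end{lemma}

\begin{proof}
The semisimple part of such an element is $\kappa$-rational, and it is conjugate over $\ov\kappa$ to an element $s$ of the given torus. By \eqref{Eq:generic}, the image of $s$ in $T$ is $a(t_w)$ for some $a\in\widehat W$. As $\psi(s)$ is conjugate to $s$, we have $\psi(s)=w'(s)$ with $w'\in W'$. Hence $aw(t_w)=w'a(t_w)$, and $w'=awa^{-1}$. So $W'$ meets the $\widehat W$-conjugacy class of every element of $W$. If $\widehat W=W$ we are done, because a finite group is not the union of the conjugates of a proper subgroup.

In type $D_r$, the group $W'$ is generated by reflections in roots $\pm e_j\pm e_k$. It contains an element permuting the pairs $\{\pm e_j\}$ in a single cycle, so these roots connect all the indices. After changing the signs of some $e_j$, it therefore contains the symmetric group on the $e_j$. It also contains $-1$, which lies in $W$ as $r$ is even. Hence it contains the reflection in some $e_j+e_k$, and $W'=W$.
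\end{proof}

\subsection{Two finite sets of Frobenius elements}

Let $(\rho_\iota)$, $\iota_0$ and $\sigma_0$ be as in Theorem~\ref{Thm:transfer}. Write $\rho_0=\rho_{\iota_0}$, $E=\Q_{p_0^n}$ and $\iota_0\sigma_0=\varphi\iota_0$. Choose a finite set of primes $\Sigma$ with $2\in\Sigma$, $p_0\notin\Sigma$ and $S\subset\Sigma\cup\{p_0\}$. We call the primes outside $\Sigma\cup\{p_0\}$ \emph{good}.

\begin{lemma}\label{Lem:tw}
For each $w\in W$ there are a good prime $\ell_w$, split in $K$, and a generic $t_w\in T(\ov\Q)$ with characteristic polynomial $P_{\ell_w}$, such that:
\begin{enumerate}
\item $\sigma_0^n(t_w)=w(t_w)$;
\item the numbers $\sigma_0^j(\alpha(t_w))$, for $\alpha\in\Phi$ and $0\leq j<n$, are pairwise distinct and different from $1$;
\item no ratio of two distinct entries of $t_w$ is a root of unity.
\end{enumerate}
\end{lemma}

\begin{proof}
By the theorems of Lang and Hensel, $H_E$ has an unramified maximal torus $T'=xTx^{-1}$ such that $\varphi^n(t)=w(t)$ whenever $xtx^{-1}\in T'(E)$. The maps $xtx^{-1}\mapsto\varphi^j(\alpha(t))$ are given by distinct non-trivial characters of $\Res_{E/\Q_{p_0}}T'$, and every neighbourhood of $1$ in $T'(E)$ is Zariski-dense in this torus. So arbitrarily near $1$ there is a non-empty open subset $U\subset T'(E)$ on which $t$ is generic and the values $\varphi^j(\alpha(t))$ are distinct and different from $1$. Near $1$, a ratio of distinct entries is not a root of unity.

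Since $U$ consists of regular elements, its conjugates form an open subset of $H(E)$, and this subset meets the open subgroup $\rho_0(\Gamma_K)$. By Chebotarev's theorem it contains $\rho_0(\Frob_{\ell_w})$ for a good prime $\ell_w$ split in $K$. The entries of the corresponding $t$ are the roots of $\iota_0(P_{\ell_w})$. Thus $t=\iota_0(t_w)$ for some $t_w\in T(\ov\Q)$, which has the stated properties.
\end{proof}

Let $\Omega$ be the compositum of the quadratic fields unramified outside $\Sigma\cup\{p_0\}$. For a good prime $\ell$, put $\zeta_\ell=1$ if $\ell$ splits in $K$ and $\zeta_\ell=i$ otherwise.

\begin{lemma}\label{Lem:T}
There is a finite set $\cT$ of good primes, whose Frobenius elements exhaust $\Gal(\Omega/\Q)$, with the following property. For each $\ell\in\cT$ there is $\tilde s_\ell\in\wt T(\ov\Q)$, with generic image $s_\ell\in T(\ov\Q)$, such that $\zeta_\ell s_\ell$ has characteristic polynomial $P_\ell$ and $\sigma_0^n(\tilde s_\ell)\in W\tilde s_\ell$.
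\end{lemma}

\begin{proof}
The image under $\rho_0$ of a coset of $\Gamma_\Omega$ is open in $H(E)$ or in $\iota_0(i)H(E)$. So the coset contains some $\Frob_\ell$, with $\ell$ good, for which $\iota_0(\zeta_\ell)^{-1}\rho_0(\Frob_\ell)$ is generic. This element lifts to $\wt H(E)$ by Definition~\ref{Def:type}(i). The lift is conjugate over $\ov E$ to an element of $\wt T$, which is algebraic because its image in $T$ is. Write it as $\iota_0(\tilde s_\ell)$. Its conjugacy class is fixed by $\varphi^n$, so $\sigma_0^n(\tilde s_\ell)\in W\tilde s_\ell$.
\end{proof}

Let $L_0$ be a finite Galois extension of $\Q$ containing $M$, $i$, the coordinates of all the $t_w$ and $\tilde s_\ell$, and $\sqrt\ell$ for all $\ell\in\cT$. For the rest of the section let $p$ and $\iota$ be as in Theorem~\ref{Thm:transfer}, and put $q=p^n$ and $k=\Q_q$. Then $\Gamma_k$ acts on $\iota(L_0)$ through the powers of $\sigma_0^n$.

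We are free to exclude finitely many $p$, since we can make them ramify by enlarging $L_0$. We therefore assume that $p$ is large in terms of $N$, $n$, $p_0$, $\Sigma$ and the primes and algebraic numbers chosen above.

\subsection{The monodromy group}

\begin{proposition}\label{Prop:monodromy}
After conjugation, $\rho_\iota(\Gamma_K)$ is a Zariski-dense subgroup of $H(k)$, and $\rho_\iota(\gamma)\in\iota(i)H(\ov k)$ for $\gamma\notin\Gamma_K$. The action of $\rho_\iota$ on $H$ by conjugation defines a continuous homomorphism $\rho_\iota^\ad:\Gamma\to H^\ad(k)$.
\end{proposition}

\begin{proof}
Let $\mathbf Y$ be the Zariski closure of $\rho_\iota(\Gamma_K)$. It is reductive. By a theorem of Serre, the kernel of the map from $\Gamma$ to the component group of the Zariski closure of $\rho_\iota(\Gamma)$ does not depend on the place (see \cite[\S6]{LP} and \cite[\S5.3]{BLGGT}). Comparing with $\iota_0$, we see that $\mathbf Y$ is connected and contains no $\rho_\iota(\gamma)$ with $\gamma\notin\Gamma_K$.

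For good $\ell$ split in $K$, the polynomial $P_\ell$ is fixed by $\sigma_0^n$, so $\iota(P_\ell)\in k[x]$. Hence the character of $\rho_\iota|_{\Gamma_K}$ takes values in $k$. Moreover, by Lemma~\ref{Lem:tw} for $w=1$, the element $\rho_\iota(\Frob_{\ell_1})$ has distinct eigenvalues in $k$. It follows that $\rho_\iota|_{\Gamma_K}$ can be conjugated into $\GL_N(k)$ with this element diagonal \cite[Appendix~A.1]{BLGGT}. A maximal torus $T'$ of $\mathbf Y$ containing it is then diagonal.

The Zariski closure of the set of these $P_\ell$ can be computed at $\iota_0$ or at $\iota$. It is the set of characteristic polynomials of $T$ in the first case and of $T'$ in the second. As $T'$ is irreducible, it is obtained from $T$ by permuting the entries. So we may assume $T'=T$. The Weyl group of $\mathbf Y$ then lies in $\widehat W$.

We claim that every root $\beta$ of $\mathbf Y$ lies in $\Phi$. It is a difference of two weights of $V$, which settles type $C_r$. In the orthogonal types, Definition~\ref{Def:type}(iii) shows that $\beta$ is a weight of $\bigwedge^2V$, and all the non-zero weights of $\bigwedge^2V$ lie in $\Phi$. In type $E_7$, the reflection in $\beta$ belongs to $\widehat W=W$, so $\beta$ is a rational multiple of a root. If roots have squared length $2$, then differences of distinct weights have squared length $2$, $4$ or $6$. Hence the multiple is $\pm1$, and the claim holds.

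Lemma~\ref{Lem:weyl}, applied to $\kappa=k$ and the elements $\iota(t_w)$, now shows that $\mathbf Y$ has Weyl group $W$, and so has root system $\Phi$. Thus $\mathbf Y$ and $H_k$ are split groups with the same root datum, acting on $k^N$ with the same character. They are therefore conjugate under $\GL_N(k)$.

Let $\gamma\notin\Gamma_K$, so that the type is symplectic. As $\rho_\iota(\gamma)$ normalises $H$, it equals $zh$ with $z$ a scalar and $h\in H(\ov k)$. We have $z^2\in H$ and $z\notin H$, so $z=\pm\iota(i)$, and the sign can be absorbed into $h$. Finally, conjugation by $\rho_\iota(\gamma)$ preserves the Zariski-dense subgroup $\rho_\iota(\Gamma_K)\subset H(k)$, so it is defined over $k$.
\end{proof}

\subsection{Lifting to the simply connected group}

\begin{proposition}\label{Prop:spinor}
The group $\rho_\iota^\ad(\Gamma)$ lies in the image of $\wt H(k)$.
\end{proposition}

\begin{proof}
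We first treat $\Frob_\ell$ for $\ell\in\cT$. The element $h=\iota(\zeta_\ell)^{-1}\rho_\iota(\Frob_\ell)$ of $H(\ov k)$ has the characteristic polynomial of $\iota(s_\ell)$. By \eqref{Eq:generic} it has a lift $\tilde h\in\wt H(\ov k)$ conjugate to $\tilde s=a(\iota(\tilde s_\ell))$, for some $a\in\widehat W$. By Lemma~\ref{Lem:T}, the orbit $W\tilde s$ is stable under $\Gamma_k$.

Let $\tau\in\Gamma_k$. The image of $\tilde h$ in $H^\ad$ is $k$-rational, so $\tau(\tilde h)=z\tilde h$ with $z$ central. Then $z\tilde s$ is conjugate to $\tau(\tilde s)$, so $z\tilde s=w(\tilde s)$ for some $w\in W$. Since the image of $\tilde s$ in $T$ is generic, $w=1$ and $z=1$. Thus $\tilde h\in\wt H(k)$.

The cokernel of $\wt H(k)\to H^\ad(k)$ is a finite elementary abelian $2$-group. Let $\chi:\Gamma\to\{\pm1\}$ be the composite of $\rho_\iota^\ad$ with one of its characters. We have just seen that $\chi(\Frob_\ell)=1$ for $\ell\in\cT$, and we must show that $\chi=1$.

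By Definition~\ref{Def:type}(iv), inertia at $p_0$ has pro-$p$ image under $\rho_\iota$. So $\chi$ is unramified outside $\Sigma\cup\{p\}$. For an odd prime $u$, let $\omega_u$ be the quadratic character of conductor $u$. Then $\chi=\chi'\omega_p^e$, with $e\in\{0,1\}$ and $\chi'$ unramified outside $\Sigma$. For $\ell\in\cT$ we have $\sqrt\ell\in L_0$, and therefore
\[
\omega_p(\Frob_\ell)=\legendre{\ell}{p}=\frac{\sigma_0(\sqrt\ell)}{\sqrt\ell}=\legendre{\ell}{p_0}=\omega_{p_0}(\Frob_\ell).
\]
So the character $\chi'\omega_{p_0}^e$ of $\Gal(\Omega/\Q)$ is trivial on the Frobenius elements of $\cT$, and hence is trivial. As $\chi'$ is unramified at $p_0$, this gives $e=0$ and $\chi'=1$.
\end{proof}

\subsection{The residual image}

Let $\wt\Gamma\subset\wt H(k)$ be the preimage of $\rho_\iota^\ad(\Gamma)$. It is compact. It contains the centre of $\wt H$, which maps onto that of $H$, so for each $w$ it contains a lift $g_w$ of $\rho_\iota(\Frob_{\ell_w})$. Let $\bar t_w\in T(\ov\F_q)$ be the reduction of $\iota(t_w)$. As $p$ is large, $\bar t_w$ is generic, and the $q$-power Frobenius sends it to $w(\bar t_w)$.

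\begin{lemma}\label{Lem:hyperspecial}
After conjugation by an element of $H^\ad(k)$, we have $\wt\Gamma\subset\wt H(\Z_q)$.
\end{lemma}

\begin{proof}
We use Bruhat--Tits theory as summarised in \cite[\S3]{Tits}. The compact group $\wt\Gamma$ fixes a point $y$ of the building of $\wt H(k)$, which we may take in the apartment of $\wt T$. Since $\wt H$ is simply connected, the stabiliser of $y$ is $\mathcal G(\Z_q)$ for a smooth affine model $\mathcal G$ of $\wt H$ with connected fibres. The reductive quotient $\mathbf Y$ of its special fibre has maximal torus $\wt T$ and root system contained in $\Phi$.

Choose a $\mathcal G$-stable lattice in $k^N$. The semisimplification of its reduction is a representation of $\mathbf Y$, on which $\wt T$ acts as on $V$ and the image of $g_w$ has the characteristic polynomial of $\bar t_w$. By Lemma~\ref{Lem:weyl}, the root system of $\mathbf Y$ is all of $\Phi$. So $y$ is hyperspecial, and $H^\ad(k)$ permutes the hyperspecial points transitively.
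\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:transfer}]
Let $\ov\Gamma\subset H(\F_q)$ be the reduction of the image of $\wt\Gamma$ in $H(\Z_q)$. Its image in $H^\ad(\F_q)$ is a quotient of $\rho_\iota(\Gamma)$ and is contained in $X(q)$. It is enough to show that $\ov\Gamma$ contains the image of $\wt H(\F_q)$.

The image $\bar g_w\in\ov\Gamma$ of $g_w$ is generic, so it lies in a unique maximal torus $T_w$ of $H$, defined over $\F_q$. The torus $T_1$ is split, and after conjugation equals $T$. By Lemma~\ref{Lem:weyl}, the connected group generated by the $T_w$ has Weyl group $W$. So it has all the roots, and
\begin{equation}\label{Eq:generate}
\text{the tori $T_w$ generate $H$.}
\end{equation}

Put $\mathbf R=\Res_{\F_q/\F_p}H\subset\GL_{nN}$. We claim that $\ov\Gamma$ acts irreducibly on the $\F_p$-vector space $\Lie\mathbf R$. Let $\mathfrak u$ be a stable subspace. Over $\ov\F_p$ we have $\mathbf R\cong H^n$, and $\bar g_w$ acts on the root spaces of $\Res_{\F_q/\F_p}T_w$ with the eigenvalues $\alpha(\bar t_w)^{p^j}$, for $\alpha\in\Phi$ and $0\leq j<n$. These are the reductions of the numbers in Lemma~\ref{Lem:tw}(ii). As $p$ is large, they are distinct and different from $1$.

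Hence $\mathfrak u\otimes\ov\F_p$ is the sum of some root spaces and a subspace of the Cartan subalgebra, and is stable under $\Res_{\F_q/\F_p}T_w$. By \eqref{Eq:generate} it is stable under $H^n$, so it is a sum of simple factors of $(\Lie H)^n$. Frobenius permutes these factors transitively, and the claim follows.

Let $\mathbf U$ be the connected $\F_p$-group generated by the one-parameter subgroups $x\mapsto\exp(x\log u)$, where $u$ runs over the elements of order $p$ in $\ov\Gamma$. As $p$ is large, $\mathbf U\subset\mathbf R$. Since $\ov\Gamma$ normalises $\mathbf U$, the claim shows that $\mathbf U=1$ or $\mathbf U=\mathbf R$.

Suppose that $\mathbf U=1$. Then $\ov\Gamma$ has order prime to $p$. By Jordan's theorem it has an abelian subgroup of index at most some $J=J(N)$, so the elements $\bar g_w^{J!}$ commute with one another. By Lemma~\ref{Lem:tw}(iii) and the size of $p$, each of them has $N$ distinct eigenvalues. So the $\bar g_w$ have the same eigenlines and the tori $T_w$ coincide, contradicting \eqref{Eq:generate}.

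Thus $\mathbf U=\mathbf R$. Nori's theorem \cite[Theorem~B]{Nori} states that, for $p$ large in terms of $nN$, the elements of order $p$ in $\ov\Gamma$ generate the same group as those in $\mathbf U(\F_p)$. Here $\mathbf U(\F_p)=H(\F_q)$, and that group is the image of $\wt H(\F_q)$.
\end{proof}

\section{Preliminaries on lifting and potential automorphy}\label{Sec:prelim}

Put $G=H$ in the orthogonal types. In the symplectic types put
\[
G=H\circ\Z/4=(H\times\Z/4)/\langle(-1,2)\rangle,
\]
and write $\bi$ for the generator of $\Z/4$. We let $G$ act on $V\otimes\ov\Q_p$, with $\bi$ acting as the scalar $\sqrt{-1}$. An involution in $G$ is \emph{odd} if its fixed space in $\Lie H$ has dimension $\#\Phi/2$.

\begin{theorem}[Fakhruddin--Khare--Patrikis]\label{Thm:FKP}
Let $p$ be large in terms of $X$, and let $q=p^n$. Let $\bar\rho:\Gamma\to G(\F_q)$ be continuous with $\bar\rho^{-1}(H)=\Gamma_K$. Assume that $\bar\rho(c)$ is odd and that $\Gamma_{K(\mu_p)}$ acts absolutely irreducibly on $V$. Suppose given lifts $\rho_v:\Gamma_{\Q_v}\to G(\Z_q)$ of $\bar\rho|_{\Gamma_{\Q_v}}$, for $v=p$ and for the ramified primes $v$, such that:
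\begin{enumerate}
\item for $v\neq p$, $\rho_v$ is a formally smooth point of the generic fibre of the lifting ring;
\item $\rho_p$ is crystalline with regular Hodge--Tate cocharacter.
\end{enumerate}
Then $\bar\rho$ has a finitely ramified lift $\rho:\Gamma\to G(\Z_q)$ whose image contains the kernel of $H(\Z_q)\to H(\F_q)$. Moreover $\rho|_{\Gamma_{\Q_p}}$ is crystalline with the same Hodge type as $\rho_p$, and lies on the same irreducible component of the generic fibre of the crystalline lifting ring.
\end{theorem}

This is a case of \cite[Theorem~A]{FKP}. It is essential for us that the lift has coefficients in $\Z_q$ itself. In general that theorem enlarges the coefficient ring, but it does not do so when all the $\rho_v$ are formally smooth points \cite[Remark~1.3 and \S1.3]{FKP}. At $p$ this is automatic, since the generic fibre of the crystalline lifting ring is regular \cite[\S3.3]{BG}.

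\begin{theorem}[{\cite[Theorem~C]{BLGGT}}]\label{Thm:BLGGT}
Let $p\geq2(N+1)$ and let $\rho:\Gamma\to\GL_N(\ov\Q_p)$ be continuous and finitely ramified. Assume that:
\begin{enumerate}
\item $\rho$ is symplectic with odd multiplier, or orthogonal with even multiplier;
\item $\rho|_{\Gamma_{\Q_p}}$ is potentially diagonalisable with distinct Hodge--Tate weights;
\item the reduction of $\rho$ is irreducible on $\Gamma_{\Q(\mu_p)}$.
\end{enumerate}
Then $\rho$ becomes automorphic over a finite totally real Galois extension $F'/\Q$, and $\rho$ is a member of a compatible system.
\end{theorem}

A crystalline representation is potentially diagonalisable, in particular, if it lies on the same geometric component of the crystalline lifting ring as a sum of characters \cite[\S1.4]{BLGGT}.

\begin{lemma}\label{Lem:extra}
In Theorem~\ref{Thm:BLGGT}, assume that $\rho$ is crystalline at $p$ and irreducible on every open subgroup of $\Gamma$. Then inertia at $p$ acts unipotently in every member of the compatible system at a place not above $p$. If $\rho$ is orthogonal with trivial multiplier, then every member is orthogonal with trivial multiplier on an open subgroup.
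\end{lemma}

\begin{proof}
Let $F\subset F'$ be the fixed field of a decomposition group at $p$. Then $F'/F$ is solvable, and $F$ has a prime $v$ with $F_v=\Q_p$. By solvable descent \cite[\S2.2]{BLGGT}, $\rho|_{\Gamma_F}$ is attached to a regular algebraic polarised cuspidal representation $\pi$ of $\GL_N$ over $F$. By Chebotarev's theorem, the restriction to $\Gamma_F$ of every member of the system is attached to $\pi$ as well.

Local-global compatibility holds up to semisimplification at all finite primes, including those dividing the residue characteristic of the coefficients \cite[Theorem~2.1.1]{BLGGT}, \cite{BLGGT2}. Since $\rho$ is crystalline, the Weil group representation attached to $\pi_v$ is unramified. This gives the first assertion.

If $\rho$ is orthogonal with trivial multiplier, then all the Galois representations attached to $\pi$ are self-dual with trivial multiplier. They are orthogonal by the sign theorem of Bella\"iche and Chenevier \cite{BC}, in the form given in \cite[Theorem~2.1.1]{BLGGT}.
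\end{proof}

\section{Construction of the compatible system}\label{Sec:construction}

We need a residual representation to which Theorem~\ref{Thm:FKP} applies without any congruence condition on the prime. We obtain it from a solvable Artin representation.

\subsection{Solvable extensions}

Let $Q_8$ be the quaternion group. For $\Delta=Q_8^d\wr\Z/m$, we write $\Delta\circ\Z/4$ for the central product in which $\bi^2=(-1,\dots,-1)$.

\begin{lemma}\label{Lem:wreath}
Let $L/\Q$ be a finite Galois extension containing $i$, and let $m\geq1$.
\begin{enumerate}
\item Let $\Delta=(\Z/2)\wr\Z/m$ and $e\in(\Z/2)^m$. There is a homomorphism $\eta:\Gamma\to\Delta$ with $\eta(\Gamma_L)=\Delta$ and $\eta(c)=e$.
\item Let $\Delta=Q_8^d\wr\Z/m$ with $d\geq1$. There is a homomorphism $\eta:\Gamma\to\Delta\circ\Z/4$ with $\eta^{-1}(\Delta)=\Gamma_{\Q(i)}$ and $\eta(\Gamma_L)=\Delta$, such that $\eta(c)=(x_1,\dots,x_{dm})\bi$ with all $x_j\in Q_8$ of order $4$.
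\end{enumerate}
\end{lemma}

\begin{proof}
Choose a totally real cyclic field $F$ of degree $m$ with $F\cap L=\Q$, and representatives $\gamma_1,\dots,\gamma_m\in\Gamma_L$ for $\Gamma/\Gamma_F$. Write $\gamma\gamma_j\in\gamma_{\gamma(j)}\Gamma_F$. A homomorphism $\tau:\Gamma_F\to Q$ induces a homomorphism $\Gamma\to Q\wr\Z/m$ with coordinates $\tau(\gamma_{\gamma(j)}^{-1}\gamma\gamma_j)$. It sends $c$ to the tuple of images of the complex conjugations at the $m$ real places of $F$. For $a\in F^\times$ let $\chi_a$ be the associated quadratic character of $\Gamma_F$.

(i) Take $\tau=\chi_a$, where $a$ has the signs prescribed by $e$. By weak approximation we may also require that, for some prime split completely in $FL$, the element $a$ has valuation $1$ at one prime of $F$ above it and $0$ at the others. The conjugates of $a$ are then independent modulo squares in $FL$, so $\eta(\Gamma_L)=\Delta$.

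(ii) The group $Q_8\circ\Z/4$ is the central extension of $(\Z/2)^2\times\Z/2$ by $\{\pm1\}$ with class $x^2+xy+y^2+z^2$. Let $a\in F\setminus\{0,-1\}$ and $b=-1-a$. The pullback of this class along $(\chi_a,\chi_b,\chi_{-1})$ is
\[
(a,-1)+(a,b)+(b,-1)+(-1,-1)=(-a,-b)=(-a,1+a)=0\in\Br F.
\]
So the three characters lift to a homomorphism $\Gamma_F\to Q_8\circ\Z/4$. It sends a complex conjugation to some $x\bi$ of square $1$, and then $x$ has order $4$.

Choose $d$ such pairs $(a,b)$, and $2d$ odd primes split completely in $FL$, one for each of the $2d$ elements. By weak approximation we can arrange that each element has valuation $1$ at one prime of $F$ above its own rational prime, and valuation $0$ at all other primes above the $2d$ chosen ones. The $2dm$ conjugates are then independent modulo squares in $FL$.

Let $\eta$ be induced from the resulting homomorphism $\Gamma_F\to(Q_8\circ\Z/4)^d$. The $\gamma_j$ fix $i$, so all the coordinates of $\eta(\gamma)$ have the same image $\chi_{-1}(\gamma)$ in $\Z/2$. This means that $\eta$ takes values in $\Delta\circ\Z/4$, with $\eta^{-1}(\Delta)=\Gamma_{\Q(i)}$. The group $\eta(\Gamma_{FL})$ maps onto the Frattini quotient $(\Z/2)^{2dm}$ of $Q_8^{dm}$, so it equals $Q_8^{dm}$. Hence $\eta(\Gamma_L)=\Delta$.
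\end{proof}

\begin{lemma}\label{Lem:embed}
For each type $X$ one can choose the data in Lemma~\ref{Lem:wreath}, using part (ii) in the symplectic types, so that the following holds. For every prime $p\nmid\#\Delta$ there is a homomorphism from the target of $\eta$ to $G(\Z_p)$ such that:
\begin{enumerate}
\item $\Delta$ maps into the image of $\wt H(\Q_p)$ and acts absolutely irreducibly on $V\otimes\F_p$;
\item $\eta(c)$ maps to an odd involution;
\item $\bi$, if present, maps to $\bi$ in the symplectic types and to $1$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
The prime $p$ is odd, so $-1$ is a sum of two squares in $\Z_p$ and $Q_8$ embeds in $\SL_2(\Z_p)$. In each case below, $V$ is a sum of $m$ pairwise non-isomorphic absolutely irreducible representations of the base group of the wreath product, and $\Z/m$ permutes them transitively. As $p\nmid\#\Delta$, this gives the irreducibility. Lying in the image of $\wt H(\Q_p)$ is a condition only in types $B_r$ and $D_r$, where it means that the spinor norm is trivial.

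\emph{Type $C_r$.} Take $\Delta=Q_8\wr\Z/r\subset\SL_2\wr\Z/r\subset\Sp_{2r}$. The element $(x_1,\dots,x_r)$ has eigenvalues $\pm\sqrt{-1}$. Its centraliser is a form of $\GL_r$, of dimension $r^2=\#\Phi/2$.

\emph{Type $E_7$.} Seven mutually orthogonal roots give a homomorphism $\SL_2^7\to H$. The seven factors can be indexed by the points of the Fano plane in such a way that, with $U_j$ the standard representation of the $j$-th factor,
\[
V=\bigoplus_{\lambda}\ \bigotimes_{j\in\lambda}U_j,\qquad
\Lie H=\mathfrak{sl}_2^{\oplus7}\oplus\bigoplus_{\lambda}\ \bigotimes_{j\notin\lambda}U_j,
\]
where $\lambda$ runs over the seven lines. The stabiliser of this subsystem in $W$ induces $\GL_3(\F_2)$ on the factors. An element of order $7$ in the stabiliser lifts to an element of order $7$ in the Tits group, which is an extension of $W$ by a $2$-group inside $H(\Z)$. Using it to identify the factors, we get a homomorphism $\SL_2\wr\Z/7\to H$.

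Take $\Delta=Q_8\wr\Z/7$. The element $(-1,\dots,-1)$ acts on $V$ as $-1$, as required. The element $(x_1,\dots,x_7)$ has trace $-7$ on $\Lie H$, so its fixed space has dimension $(133-7)/2=63=\#\Phi/2$.

\emph{Type $D_r$, $r=2m$.} Let $V$ be the orthogonal sum of $m$ copies of the split quadratic space $(M_2,\det)$, and let $\SL_2\times\SL_2$ act on each copy by left and right multiplication. Take $\Delta=Q_8^2\wr\Z/m$. The element $(-1,\dots,-1)$ acts trivially, so we may let $\bi$ act trivially.

The action of the simply connected group $\SL_2^{2m}$ lifts to $\wt H$. The exchange of two copies of $M_2$ is $-1$ on a four-dimensional subspace of square discriminant and $+1$ on its orthogonal complement. So it has determinant $1$ and trivial spinor norm. Finally $\eta(c)$ acts as an involution of trace $0$, whose centraliser has dimension $r(r-1)=\#\Phi/2$.

\emph{Type $B_r$.} Since $N$ is odd, the special orthogonal group of $\sum y_j^2$ is split over $\Z_p$. View $\Delta=(\Z/2)\wr\Z/N$ as a group of signed permutation matrices, and let $g\in\Delta$ act by $\det(g)g$. The image is generated by even sign changes and an element of odd order, so the spinor norm is trivial on it. Take $e$ with exactly $r$ non-zero coordinates. The eigenspaces of $\eta(c)$ then have dimensions $r$ and $r+1$, and its centraliser has dimension $r^2=\#\Phi/2$.

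\emph{Type $G_2$.} The Cayley octonions split over $\Z_p$. Take the standard basis $u_j$ $(j\in\Z/7)$ of the imaginary octonions, with $u_ju_{j+1}=u_{j+3}$. The shift $j\mapsto j+1$ is an automorphism. The sign changes of the $u_j$ that are automorphisms form a group $(\Z/2)^3$, which acts on the seven lines through its seven non-trivial characters. It is a simple $\F_2[\Z/7]$-module, hence a quotient of $\F_2[\Z/7]$.

So $\Delta=(\Z/2)\wr\Z/7$ maps onto $(\Z/2)^3\rtimes\Z/7\subset H(\Z_p)$. Take $e$ with exactly one non-zero coordinate. Its image is an involution, and all involutions of $G_2$ have centraliser of dimension $6=\#\Phi/2$.
\end{proof}

\subsection{The lift}

\begin{proof}[Proof of Theorem~\ref{Thm:exist}]
Let the Chebotarev set be given by a Galois extension $L/\Q$ and a conjugacy class in $\Gal(L/\Q)$. Enlarging $L$ and choosing a class above the given one, we may assume $i\in L$. Let $\eta$ and $\Delta$ be as in Lemmas~\ref{Lem:wreath} and~\ref{Lem:embed}.

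Since $\eta(\Gamma_L)=\Delta$, some $\gamma\in\Gamma$ restricting to the given class has $\eta(\gamma)\in\{1,\bi\}$. By Chebotarev's theorem, our set contains arbitrarily large primes $p_0$ at which $\eta$ is unramified and $\eta(\Frob_{p_0})\in\{1,\bi\}$. Fix one that does not divide $\#\Delta$ and is large enough for Theorems~\ref{Thm:FKP} and~\ref{Thm:BLGGT}. Put $q_0=p_0^n$ and $E=\Q_{q_0}$. By Lemma~\ref{Lem:embed} we may regard $\eta$ as a homomorphism to $G(\Z_{p_0})\subset G(\Z_{q_0})$. Let $\bar\rho:\Gamma\to G(\F_{q_0})$ be its reduction.

We check the hypotheses of Theorem~\ref{Thm:FKP}. The involution $\bar\rho(c)$ is odd. Since $\eta$ and $L$ are unramified at $p_0$, the groups $\Gamma_{L(\mu_{p_0})}$ and $\Gamma_L$ have the same image under $\eta$. So $\Gamma_{K(\mu_{p_0})}$ acts absolutely irreducibly.

At a ramified prime $v\neq p_0$ take $\rho_v=\eta|_{\Gamma_{\Q_v}}$. The group $H^2(\Gamma_{\Q_v},\Lie H\otimes E)$ is dual to $H^0(\Gamma_{\Q_v},\Lie H\otimes E(1))$, which vanishes because $\eta$ has finite image. So $\rho_v$ is a formally smooth point.

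At $p_0$, choose a cocharacter $\nu$ of $T$ on which the $N$ weights take distinct values, and let $\epsilon$ be the $p_0$-adic cyclotomic character. The restriction $\eta|_{\Gamma_{\Q_{p_0}}}$ is unramified and central. Hence
\[
\rho_{p_0}=\eta|_{\Gamma_{\Q_{p_0}}}\cdot(\nu\circ\epsilon^{p_0-1})
\]
is a crystalline lift of $\bar\rho|_{\Gamma_{\Q_{p_0}}}$. Its Hodge--Tate cocharacter is regular, since every root is a difference of two weights.

Let $\rho:\Gamma\to G(\Z_{q_0})$ be the lift given by Theorem~\ref{Thm:FKP}, and let it act on $V\otimes\ov\Q_{p_0}$. We have $\rho(\gamma)\in\eta(\gamma)H_1$, where $H_1$ is the kernel of $H(\Z_{q_0})\to H(\F_{q_0})$. The isogeny $\wt H\to H$ is \'etale, so $H_1$ lies in the image of $\wt H(\Z_{q_0})$. Together with Lemma~\ref{Lem:embed}, this gives condition (i) of Definition~\ref{Def:type}. Condition (ii) holds because $\rho(\Gamma_K)\supset H_1$. In particular $\rho$ is irreducible on every open subgroup.

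We now apply Theorem~\ref{Thm:BLGGT}. In the orthogonal types the multiplier of $\rho$ is trivial. In the symplectic types it is the quadratic character of $\Q(i)$, which is odd. The Hodge--Tate weights are distinct by the choice of $\nu$, and residual irreducibility was checked above.

The component of the generic fibre of the crystalline lifting ring that contains $\rho_{p_0}$ and $\rho|_{\Gamma_{\Q_{p_0}}}$ is regular and has an $E$-point, so it is geometrically irreducible. Composition with $G\to\GL_N$ maps it into one geometric component of the crystalline lifting ring for $\GL_N$. As $\rho_{p_0}$ acts on $V$ by a sum of characters, $\rho$ is potentially diagonalisable at $p_0$.

Thus $\rho=\rho_{\iota_0}$ for a compatible system $(\rho_\iota)$ and a place $\iota_0$ above $p_0$. Conditions (iii) and (iv) of Definition~\ref{Def:type} follow from Lemma~\ref{Lem:extra}.
\end{proof}

\section{Galois realisations in Chebotarev sets}\label{Sec:main}

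\begin{proof}[Proof of Theorem~\ref{Thm:main}]
Let the given Chebotarev set be defined by a conjugacy class in $\Gal(L/\Q)$. By Theorem~\ref{Thm:exist} it contains a prime $p_0$ for which some compatible system $(\rho_\iota)$ is of type $(X,n)$ at a place $\iota_0$ above $p_0$. Let $\sigma_0$ be a Frobenius element at $\iota_0$, and let $L_0$ be as in Theorem~\ref{Thm:transfer}.

Let $\cP$ be the Chebotarev set defined by the class of $\sigma_0$ in $\Gal(LL_0/\Q)$. It is contained in the given set, because $\sigma_0|_L$ is a Frobenius element of $p_0$. Above each $p\in\cP$ there is a place $\iota$ with a Frobenius element that agrees with $\sigma_0$ on $L_0$. By Theorem~\ref{Thm:transfer}, $X(p^n)$ is a quotient of $\rho_\iota(\Gamma)$. The corresponding extension of $\Q$ is unramified outside $S\cup\{p\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:sim}]
Start from the Chebotarev set of primes $p\equiv a\pmod m$, and apply Theorem~\ref{Thm:main} successively to the finitely many pairs $(X,n)$.
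\end{proof}

\begin{remark}
The same groups occur over any number field $F$ for all but finitely many $p\in\cP$. Indeed, an extension of $\Q$ with simple Galois group is linearly disjoint from the Galois closure of $F$ as soon as it has larger degree.
\end{remark}

\begin{remark}\label{Rem:limits}
Consider the set of $\sigma\in\Gamma$ whose class in some finite Galois extension defines a Chebotarev set on which $X(p^n)$ is always realised. Theorem~\ref{Thm:main} says that this open set is dense in $\Gamma$. We do not know that it has full Haar measure, which would give a set of primes of density one. For that one would seem to need some independence between the coefficient fields of different compatible systems, such as Maeda's conjecture provides in \cite{Wiese}.

The list of types is dictated by the two theorems of \S\ref{Sec:prelim}. The group $H^\ad$ contains an odd involution only when $-1\in W$. Among such types, $F_4$ and $E_8$ are excluded because they have no non-trivial representation with one-dimensional weight spaces, so the Hodge--Tate weights cannot be made distinct.
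\end{remark}

\end{document}
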